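\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{OP}{Open Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\mass}{\mathrm{mass}}

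\title[The interface of the long-range Ising model]{Fractional Brownian scaling limit for the interface of the two-dimensional long-range Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-dimensional Ising ferromagnet with couplings $\|a-b\|^{-\alpha}$, $2<\alpha<3$, on a tall cylinder of circumference $N$ with plus spins at the top and minus spins at the bottom. At every sufficiently low temperature, we prove that the interface fluctuates on the scale $N^H$, where $H=\frac{\alpha-2}2$, and that after rescaling it converges in law, for the uniform topology, to the periodic fractional Brownian motion of Hurst index $H$. The amplitude of the limit is exactly $1/(2m^*\sqrt\beta)$, where $m^*$ is the spontaneous magnetisation.

Such a limit, with no trace of the lattice in its amplitude, was obtained by Garban for the discrete Gaussian chain at high temperature. That chain is an effective model for the interface studied here. Our proof uses no cluster expansion. It combines a Peierls estimate obtained by sorting translated copies of the system, cluster swapping, Gaussian domination, and the equality case of the Cram\'er--Rao inequality.
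\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context.}
In the nearest-neighbour Ising model on $\Z^2$, the line separating the two phases is asymptotically Brownian. This was established at low temperature by Gallavotti and Higuchi \cite{Gal,Hig}, and up to the critical point by Greenberg and Ioffe \cite{GI}. See \cite{JL,LL} for recent progress in higher dimensions.

A different behaviour is expected when the couplings decay like $\|a-b\|^{-\alpha}$ with $2<\alpha<3$. Suppose that one discards all overhangs of the interface and all droplets in the two phases. Two columns at a large distance $r$, whose heights differ by $h\ll r$, then interact with an energy close to $2h^2r^{-\alpha}$. This leads to the \emph{discrete Gaussian chain}, an integer-valued field on $\Z$ with a quadratic long-range Hamiltonian, studied by Kjaer and Hilhorst \cite{KH} and by Fr\"ohlich and Zegarlinski \cite{FZ}. The latter predicted fluctuations of order $N^{(\alpha-2)/2}$. Much is now known about this effective model.
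\begin{itemize}
\item Garban \cite{Gar} proved, at high temperature and for suitable couplings, that the chain converges to fractional Brownian motion. Its amplitude is that of the real-valued chain, a phenomenon he named \emph{invisibility of the integers}.
\item Delocalisation at all temperatures was shown in \cite{CELR2}, and the order of the variance was found in \cite{CDL}. A disordered version is treated in \cite{CDFL}.
\end{itemize}
For the Ising model itself, Coquille, van Enter, Le Ny and Ruszel \cite{CELR} proved that there are no Dobrushin states. To our knowledge, neither the order of the fluctuations nor a scaling limit was known, for any $\alpha\in(2,3)$ and at any temperature.

The reduction to the chain is not a small perturbation, even at low temperature. The surface tension is infinite. A site at distance $y$ from the interface feels the opposite phase through a field of order $y^{2-\alpha}$, which is not summable in $y$. Finally, as we shall see, the droplets change the limit.

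\subsection{Main result.}
Fix $\alpha\in(2,3)$. Let $N$ be even, $\T=\Z/N\Z$ and $L=N^2$. The sites are the points $a=(x,y)$ of the cylinder $\T\times(\Z+\frac12)$, and the couplings are
\[
J(x,y)=\sum_{k\in\Z}\big((x+kN)^2+y^2\big)^{-\alpha/2}.
\]
We freeze $\sigma(x,y)=\sgn y$ outside the slab $\{|y|<L\}$ and consider the Ising measure
\[
\P(\sigma)\propto\exp\Big(\beta\sum_{\{a,b\}}J(a-b)\sigma_a\sigma_b\Big),
\]
where the sum is over the pairs of distinct sites which meet the slab. The \emph{height} $\phi_x$ of column $x$ is the largest integer $h$ which minimises
\begin{equation}\label{e.height}
n_x(h)=\#\{y:\sigma(x,y)\neq\sgn(y-h)\}.
\end{equation}
Let $\bar\phi$ be the average of $\phi$ and $H=\frac{\alpha-2}2$. Define $h_N\in C(\R/\Z)$ by linear interpolation of
\[
h_N(x/N)=N^{-H}(\phi_x-\bar\phi).
\]

Put $c_\alpha=\int_\R(1-\cos x)|x|^{-\alpha}dx$. The \emph{periodic fractional Brownian motion} is
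\[
B^H_t=\sum_{n\geq1}\Big(\frac{2}{c_\alpha(2\pi n)^{\alpha-1}}\Big)^{1/2}\big(g_n\cos2\pi nt+g_n'\sin2\pi nt\big),
\]
where the $g_n,g_n'$ are independent standard Gaussians. It is the process with zero average and formal density $\exp\big(-\frac14\int_0^1\int_\R(B_t-B_{t'})^2|t-t'|^{-\alpha}dt'dt\big)$. Finally, $m^*=m^*(\beta)$ is the spontaneous magnetisation of the Ising model on $\Z^2$ with couplings $\|a-b\|_2^{-\alpha}$.

\begin{theorem}\label{th.main}
For every $\alpha\in(2,3)$ there is $\beta_0<\infty$ such that, for every $\beta\geq\beta_0$, as $N\to\infty$,
\[
h_N\longrightarrow\frac1{2m^*\sqrt\beta}\,B^H\qquad\text{in law in }C(\R/\Z).
\]
Moreover, with probability tending to one, exactly one Peierls contour winds around the cylinder, and it crosses each column $x$ only at heights within $\log N$ of $\phi_x$.
\end{theorem}

Let us comment on this statement.
\begin{enumerate}
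\item By the second assertion, the invariance principle holds for the geometric interface. The definition \eqref{e.height} is only a convenient parametrisation.
\item The limit is that of the \emph{real-valued} chain with weight $\exp\big(-2\beta (m^*)^2\sum_{\{x,x'\}}J(x-x',0)(\phi_x-\phi_{x'})^2\big)$. The lattice is therefore invisible, and the only effect of the thermal fluctuations of the two phases is the factor $(m^*)^2$. This is the factor suggested by the sharp-kink approximation in the theory of fluid interfaces \cite{ND}.
\item The amplitude is of order $\beta^{-1/2}$, although the steps of the interface have a density which is exponentially small in $\beta$. In the nearest-neighbour model the amplitude is itself exponentially small.
\end{enumerate}

\subsection{Idea of the proof.}
We bound from above both the variance and the Fisher information of linear statistics of $\phi$. The product of the two bounds tends to one, which forces the limit to be Gaussian.

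The bound on the variance comes from reflection positivity in the horizontal direction. The bound on the Fisher information is the main difficulty. In a height model one would raise the field by one unit on a set $U$ and compute the change of energy. In the Ising model, raising the columns of $U$ shears both phases along entire vertical lines, at a cost proportional to $L$.

We avoid this shear by working with two copies of the system. One of them is raised \emph{as a whole}, which costs nothing. The two copies then exchange their interfaces above $U$, by a cluster swap which leaves most of the bulk in place. This estimates the second differences of $\log\pi$, where $\pi$ is the law of $\phi$, and nothing more is needed. The swap goes back to \cite{vdB,CMR,She}. The use of finite shifts in the Cram\'er--Rao inequality is in the spirit of \cite{Bar}.

For the swap to succeed, droplets and overhangs must be sparse. Long-range Peierls arguments usually rely on multiscale contours \cite{FS,ABEH}. In Section \ref{s.peierls} we instead obtain a Peierls estimate for ordinary contours, in the presence of the interface, from a rearrangement inequality. Section \ref{s.swap} sets up the swap. Sections \ref{s.fisher} and \ref{s.var} contain the two bounds, and Section \ref{s.proof} combines them.

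\section{Preliminaries}

\subsection{Notation.}
We use throughout the parameters
\[
s=\alpha-2=2H,\quad\gamma=\frac{s^2(1-s)}{20},\quad\delta=\frac{s^4(1-s)}{1000},\quad\eta=\frac\delta{20},\quad w=\lfloor N^\gamma\rfloor,\quad D=N^{(3-s)/2}.
\]
We take $\beta$ large in terms of $\alpha$, and then $N$ large. Unless stated otherwise, the constants $c,C$ depend only on $\alpha$.

Write $|a-b|$ for the graph distance and $\la a\ra=1+|a|$, so that $\la a+b\ra\leq\la a\ra\la b\ra$. Let $\kappa(a)=\la a\ra^{-\alpha}(1+\la a\ra/N)$. Then $J\leq C\kappa$. If $Q$ is at distance at least $\ell\geq1$ from $a$ and has at most $n\leq\infty$ sites in each column, then
\begin{equation}\label{e.tail}
\sum_{b\in Q}\kappa(a-b)\leq C\min(\ell^{-s},n\ell^{-1-s}).
\end{equation}
Both $\kappa$ and $\tilde\kappa(a)=\la a\ra^{8\eta}\kappa(a)$ are summable uniformly in $N$, decrease with $|a|$, and change by a bounded factor when $|a|$ doubles. In particular $\tilde\kappa*\tilde\kappa\leq C\tilde\kappa$.

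Let $\P_j$ be the translate of $\P$ by $j$ rows upwards. Its slab is $\{|y-j|<L\}$ and its support is
\[
\Omega_j=\{\sigma:\ \sgn(y-j-L)\leq\sigma(x,y)\leq\sgn(y-j+L)\}.
\]
Whenever finitely many $\P_j$ are considered together, they are normalised restrictions of one weight $\wt(\sigma)=\exp(-\beta\sum J(a-b)|\sigma_a-\sigma_b|)$, the sum being over the pairs which meet a large common slab.

\subsection{Sorting configurations.}
Given configurations $\sigma^1,\dots,\sigma^n$, let $\sigma^{(1)}\geq\dots\geq\sigma^{(n)}$ be obtained by sorting their values at each site. We use the following extension of the four functions theorem of Ahlswede and Daykin.

\begin{theorem}[\cite{RS,AK}]\label{th.RS}
Let $f_1,\dots,f_n,g_1,\dots,g_n$ be non-negative functions on $\{\pm1\}^V$, with $V$ finite. If $\prod_if_i(\sigma^i)\leq\prod_ig_i(\sigma^{(i)})$ for all $\sigma^1,\dots,\sigma^n$, then $\prod_i\sum_\sigma f_i(\sigma)\leq\prod_i\sum_\sigma g_i(\sigma)$.
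\end{theorem}

Let $n_{ab}=\#\{i:\sigma^i_a=1,\sigma^i_b=-1\}$, and call $\sum_{\{a,b\}}J(a-b)\min(n_{ab},n_{ba})$ the \emph{gain} of the family.

\begin{corollary}\label{c.sort}
Let $j_1\leq\dots\leq j_n$ and let $\cA_i,\cB_i$ be events. Suppose that whenever $\sigma^i\in\Omega_{j_i}\cap\cA_i$ for all $i$, the gain is at least $g$ and $\sigma^{(i)}\in\cB_i$ for all $i$. Then $\prod_i\P_{j_i}(\cA_i)\leq e^{-4\beta g}\prod_i\P_{j_i}(\cB_i)$.
\end{corollary}

\begin{proof}
The two bounds defining $\Omega_j$ decrease with $j$, so $\sigma^{(i)}\in\Omega_{j_i}$. Sorting reduces the number of configurations with $\sigma_a\neq\sigma_b$ from $n_{ab}+n_{ba}$ to $|n_{ab}-n_{ba}|$. Hence $\prod\wt(\sigma^i)\leq e^{-4\beta g}\prod\wt(\sigma^{(i)})$, and Theorem \ref{th.RS} applies.
\end{proof}

\subsection{Gaussian domination.}
For $y\in\Z$ and a bounded function $u$ on $\Z$ (in particular a function on $\T$), set
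\[
\Lambda_yu(x)=\sum_{z\neq0}\frac{u(x)-u(x+z)}{(z^2+y^2)^{\alpha/2}},\qquad\hat\Lambda_y(k)=\sum_{z\neq0}\frac{1-\cos kz}{(z^2+y^2)^{\alpha/2}}.
\]
By the classical expansion of the polylogarithm, $\hat\Lambda_0(k)-c_\alpha|k|^{1+s}$ is analytic on $(-2\pi,2\pi)$ and is $O(k^2)$. Since
\begin{equation}\label{e.diff}
\sum_{z\neq0}z^2\big(|z|^{-\alpha}-(z^2+y^2)^{-\alpha/2}\big)\leq C|y|^{1-s},
\end{equation}
we have, for $0<|k|\leq\pi$,
\begin{equation}\label{e.symbol}
0\leq1-\hat\Lambda_y(k)/\hat\Lambda_0(k)\leq\min(1,C|ky|^{1-s}).
\end{equation}

Write $m_\phi(a)=\E[\sigma_a\mid\phi]$. The next statement is the Gaussian domination of \cite{FILS}, with each column regarded as one vector-valued spin. See \cite{SV} for an earlier use of reflection positivity along an interface.

\begin{proposition}\label{pr.GD}
For $u:\T\to\R$, a row $y_0$, and an interval $I$ of integers which meets $[-L,L]$,
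\[
\E\Big[\exp\Big(\sum_{x\in\T,\,|y|<L}\Lambda_{y-y_0}u(x)\,m_\phi(x,y)\Big)\Bigm|\phi\in I^\T\Big]\leq\exp\frac{\la u,\Lambda_0u\ra_{\ell^2(\T)}}{2\beta}.
\]
\end{proposition}

\begin{proof}
Work with the rows of the slab together with the row $y_0$, and let
\[
\mathcal Dg(x,y)=\sum_{x'\neq x}\sum_{y'}J(x-x',y-y')\big(g(x,y')-g(x',y')\big).
\]
Since $\phi_x$ depends only on column $x$, the conditioned measure is proportional to $e^{-\frac\beta2\la\sigma,\mathcal D\sigma\ra}\prod_x\nu(d\sigma(x,\cdot))$ for some measure $\nu$. Let $Z(g)$ be its total mass after replacing $\sigma$ by $\sigma+g$ in the exponent.

The function $\|a\|_2^{-\alpha}$ is a positive mixture of the kernels $K_0(m\|a\|_2)$. Hence, for $x\neq0$, $(x^2+y^2)^{-\alpha/2}$ is a positive mixture of the functions $e^{-\lambda|x|}e^{ipy}$. It follows that the interaction between two halves of the cylinder is positive semidefinite under the reflection which exchanges them. Cauchy--Schwarz gives $Z(g)^2\leq Z(g')Z(g'')$, where $g',g''$ are the symmetric extensions of the two halves of $g$.

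Maximise $Z$ over the finitely many functions whose columns are taken from those of a given $g$. Choose a maximiser with the fewest pairs of unequal neighbouring columns. It has none, since reflecting through such a pair would produce a maximiser with fewer. As $\mathcal D$ annihilates horizontally constant functions, $Z(g)\leq Z(0)$. Take $g(x,y)=-\beta^{-1}u(x)1_{y=y_0}$ and apply Jensen's inequality conditionally on $\phi$.
\end{proof}

\section{A Peierls estimate in the presence of an interface}\label{s.peierls}

\subsection{Contours and walls.}
Let $\Gamma$ be the set of dual edges separating nearest neighbours with opposite spins, oriented so that the plus spin is on the left.

\begin{proposition}\label{pr.peierls}
Let $E$ be a set of oriented dual edges, of which $e_+$ point east and $e_-$ point west. Then
\[
\P(E\subset\Gamma)\leq\exp\big(-2\beta(|E|-|e_+-e_-|)\big).
\]
\end{proposition}

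\begin{proof}
We may assume that $E$ lies between the heights $-L$ and $L$. Let $v$ be its number of vertical edges. Consider the $2Nn$ maps $(x,y)\mapsto(\pm x+x_0,y+j)$, with $x_0\in\T$ and $1\leq j\leq n$. Each carries $\P$ to $\P_j$, and $\{E\subset\Gamma\}$ to an event $\cA_i$.

Take one configuration in each $\cA_i$, and nearest neighbours $a,b$ at heights between $2L-1$ and $n-2L+1$. If $a,b$ are in the same row, then $n_{ab},n_{ba}\geq v$, thanks to the reflections. If $a$ is above $b$, then $n_{ab}\geq2e_+$ and $n_{ba}\geq2e_-$. As $J(a-b)\geq1$, Corollary \ref{c.sort} gives
\[
\P(E\subset\Gamma)^{2Nn}\leq\exp\big(-4\beta N(n-4L)(v+2\min(e_+,e_-))\big).
\]
Let $n\to\infty$.
\end{proof}

Split $\Gamma$ into non-crossing loops, the \emph{contours}, by turning left at each vertex of degree four. Their winding numbers belong to $\{0,\pm1\}$ and add up to $1$. Let $\cI$ be the event that only one contour, $\Gamma_0$, winds. Outside $\cI$ there are two contours of opposite windings. Each has length at least $N$, and their union has $e_+=e_-$. A union bound gives $\P(\cI^c)\leq e^{-N}$.

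On $\cI$, call a column \emph{simple} if $\Gamma_0$ crosses it exactly once. In analogy with \cite{Dob}, the \emph{walls} are the contractible contours, together with the pieces of $\Gamma_0$ left after deleting its crossings of simple columns. Such a piece contains all the crossings by $\Gamma_0$ of each column it crosses, and there are at least three of them. So a wall of length $\ell$ has $|e_+-e_-|\leq\ell/3$.

Let $M$ be the set of sites adjacent to an edge of a wall. The sites adjacent to a contour arc of length $\ell$ form a connected set, of size between $\ell/2$ and $2\ell$. For every set $Q$ of sites,
\begin{equation}\label{e.product}
\P(\cI,\ Q\subset M)\leq e^{-\beta|Q|/2}\Big(1+\sum_{\ell\geq1}C\ell3^\ell e^{-\beta\ell/3}\Big)^{|Q|}\leq(2e^{-\beta/2})^{|Q|}.
\end{equation}
Indeed, in a minimal family of walls covering $Q$, each wall has a site of $Q$ to itself. Their union $E$ has at least $|Q|/2$ edges, and $\P(E\subset\Gamma)\leq e^{-4\beta|E|/3}$.

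\subsection{Sparseness.}
A \emph{chain from $o$} is a possibly empty sequence of disjoint finite connected sets $F_1,\dots,F_k$, with points $z_i\in F_i$. Setting $z_0=o$, define
\[
\cost=\sum_{i=1}^k\big(|F_i|+\log\la z_i-z_{i-1}\ra\big),\qquad\mass=\sum_{i=1}^k|F_i\cap M|.
\]
Let $\theta=\beta/200$ and, taking suprema over the chains from $o$,
\[
\xi_*(o)=\sup(\theta\,\mass-\cost),\qquad\xi(o)=\sup(\theta\,\mass-4\,\cost).
\]
Then $0\leq\xi\leq\xi_*$ and
\begin{equation}\label{e.lip}
\xi(o')\leq\xi(o)+4\log\la o-o'\ra.
\end{equation}
By \eqref{e.product}, $\E[1_\cI e^{100\theta|Q\cap M|}]\leq3^{|Q|}$. Bounding the supremum by a sum over chains gives
\begin{equation}\label{e.xi}
\E[1_\cI e^{100\xi_*(o)}]\leq\sum_{k\geq0}\Big(\sum_z\la z\ra^{-100}\sum_{F\ni o\text{ connected}}(3e^{-100})^{|F|}\Big)^k\leq2.
\end{equation}
Call $\sigma\in\Omega_j$ \emph{regular} if $\cI$ holds and $\xi_*(x,y)\leq\log N$ whenever $|y-j|\leq10L$. By \eqref{e.xi},
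\begin{equation}\label{e.reg}
\P(\sigma\text{ is not regular})\leq N^{-90}.
\end{equation}

A \emph{defect} is a site where $\sigma(x,y)\neq\sgn(y-\phi_x)$. Let $\sigma,\sigma'$ be two configurations in $\cI$, possibly equal. Primed objects refer to $\sigma'$. A finite connected set $F$ is \emph{$k$-heavy} if $|F|\leq k|F\cap(M\cup M')|$. It is \emph{heavy} if it is $K$-heavy, where $K=6\cdot41^2$.

We shall use the following \emph{greedy selection}. From a finite family of connected sets, repeatedly choose a largest one which is disjoint from those already chosen, and fix a point $z_F$ in each chosen set $F$. Every member of the family then lies within distance $2|F|-2$ of some $z_F$.

\begin{lemma}\label{l.heavy}
\begin{enumerate}
\item[(a)] A vertical segment in which at least a tenth of the sites are defects of $\sigma$ or $\sigma'$ is contained in a heavy set.
\item[(b)] A heavy set at distance at most $1$ from $o$ has at most $\frac12(\xi(o)+\xi'(o))$ sites.
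\item[(c)] If $\sigma$ is regular, every crossing of column $x$ by $\Gamma_0$ is within $\log N$ of $\phi_x$, and
\begin{equation}\label{e.slope}
|\phi_x-\phi_{x'}|\leq\eps|x-x'|+3\log N,\qquad\text{where }\eps=8/\theta.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) First suppose that at least a tenth of a vertical segment $I$ is covered by $k$-heavy sets. Greedy selection among those which meet $I$ gives disjoint sets $F_i$ with $|I|\leq40\sum|F_i|$. Then $I\cup\bigcup F_i$ is $41k$-heavy.

Let $h_x$ be the height of any crossing of column $x$ by $\Gamma_0$. A site where $\sigma(x,y)\neq\sgn(y-h_x)$ is enclosed by a contractible contour, or lies between two crossings of $\Gamma_0$. In both cases it lies between two edges of one wall, and so belongs to a $6$-heavy set. Since $n_x(\phi_x)\leq n_x(h_x)$, such sites fill at least half of the segment between $h_x$ and $\phi_x$. That segment is therefore in a $(6\cdot41)$-heavy set, and hence so is every defect. Now apply the first observation again.

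(b) The chain consisting of $F$ alone gives $\theta|F|/K\leq8(|F|+\log2)+\xi(o)+\xi'(o)$. We may assume $\theta\geq16K$.

(c) By (b) with $\sigma'=\sigma$, heavy sets have at most $\log N$ sites. So $|h_x-\phi_x|\leq\log N$, and walls have length at most $2\log N$. Follow $\Gamma_0$ between its crossings of $x$ and $x'$, along the shorter side of the cylinder. This arc has some number $v\geq|h_x-h_{x'}|$ of wall edges, and at most $|x-x'|+1$ other edges. Regularity, applied to the set of adjacent sites, gives $\theta v/2\leq2(|x-x'|+1+v)+\log N$. This implies \eqref{e.slope}.
\end{proof}

The bound \eqref{e.xi} concerns a fixed site. We also need a bound at the random site $o_x=(x,\phi_x+\frac12)$.

\begin{lemma}\label{l.anchor}
With probability tending to one, $\sigma$ is regular and $\xi(o_0)\leq2\log\log N$.
\end{lemma}

\begin{proof}
Let $\lambda=2\log\log N$. By horizontal invariance, it suffices to show that a regular configuration has $o(N)$ columns with $\xi(o_x)>\lambda$. For each such $x$ choose a chain from $o_x$ with $\theta\,\mass\geq4\,\cost+\lambda$. By regularity its cost is at most $\frac13\log N$. All its sites $z$ satisfy $\la z-o_x\ra\leq e^{\cost}$.

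Let $X_n$ be the set of those $x$ whose chain has cost in $[n-1,n)$. Let $x_1<\dots<x_m$ be a maximal $2e^n$-separated subset, so that $|X_n|\leq5e^nm$. The corresponding chains are disjoint, and we concatenate them. By \eqref{e.slope} and the concavity of the logarithm, the resulting chain has cost at most
\[
2\sum_i\cost_i+\sum_i\log\la o_{x_{i+1}}-o_{x_i}\ra\leq2\sum_i\cost_i+m\log\frac{5N\log N}m.
\]
Regularity now gives $m(2n-2+\lambda)\leq\log N+m\log(5N\log N/m)$. So either $m\leq\log N$ or $m\leq Ce^{-2n-\lambda}N\log N$. Summing over $n\leq1+\frac13\log N$, we get $\sum|X_n|\leq CN^{1/3}\log N+CN/\log N$.
\end{proof}

\subsection{Good height functions.}
Recall that $\pi$ is the law of $\phi$. Its support consists of all integer points of $[-L,L]^\T$. We call $\phi$ \emph{good} if
\[
\max_x|\phi_x|\leq L-D\qquad\text{and}\qquad\P(\sigma\text{ is not regular}\mid\phi)\leq N^{-40}.
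\]
This property is invariant under horizontal translations, and it implies \eqref{e.slope}. In particular, a site at vertical distance $\ell$ from a good $\phi$ is at distance at least $\ell-3\log N$ from every site on the other side of $\phi$.

\begin{lemma}\label{l.good}
We have $\pi(\phi\text{ is not good})\leq CN^{-(1+s)/2}\log N$.
\end{lemma}

\begin{proof}
We use a form of log-concavity, derived from the four functions theorem as in \cite{KL}. Let $d=\lceil\log N\rceil+1$. Let $\cA_h$ (resp.\ $\cB_h$) be the event that each segment of $d$ sites in column $0$ has at most $d/10$ (resp.\ $d/5$) sites where $\sigma\neq\sgn(y-h)$. By Lemma \ref{l.heavy}, a regular configuration belongs to $\cA_{\phi_0}$.

Let $|k|\le h$ and $j=h+k$. If $\sigma\in\cA_h$ and $\sigma'\in\cA_k$, then $\sigma\vee\sigma'\in\cB_k$ and $\sigma\wedge\sigma'\in\cB_h$. Corollary \ref{c.sort}, applied to $\P_0$ and $\P_j$, gives
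\[
\P(\cA_h)\P(\cA_{-h})\leq\P(\cB_k)\P(\cB_{-k}).
\]
By the symmetry $\sigma(x,y)\mapsto-\sigma(x,-y)$, this means $\P(\cA_{\pm h})\leq\P(\cB_k)$. The events $\cB_k$ and $\cB_{k'}$ are disjoint when $|k-k'|\geq d$, so $\P(\cA_{\pm h})\leq d/(2h+1)$. A regular configuration with $\max|\phi|>L-D$ has $|\phi_0|\geq L-2D$, so these configurations have probability at most $CdD/L$. The second condition in the definition fails with probability at most $N^{-50}$, by \eqref{e.reg}.
\end{proof}

\section{Swapping clusters between two conditioned configurations}\label{s.swap}

\subsection{The swap.}
Write $\P_{j,\phi}$ for $\P_j$ conditioned to have height function $\phi$. Let $\sigma\sim\P_{j,\phi}$ and $\sigma'\sim\P_{j',\phi'}$ be independent. We always assume that the two slabs intersect and that $\phi-j$ and $\phi'-j'$ are good. Put $\tau=(\sigma-\sigma')/2$, and let
\begin{itemize}
\item $S$ be the set of sites between $\phi$ and $\phi'$;
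\item $R$ be the set of sites which belong to exactly one of the two slabs;
\item $\Delta$ be the set of sites outside $S$ which are defects of $\sigma$ or of $\sigma'$.
\end{itemize}
The sets $S$ and $R$ are deterministic, and $\Delta$ is a function of $\sigma+\sigma'$.

In column $x$, take the longest (possibly empty) segment which starts immediately above $\max(\phi_x,\phi'_x)$ and has at least half of its sites in $\Delta$. Do the same below $\min(\phi_x,\phi'_x)$. The \emph{lock} of the column is the union of these two segments and of the sites between them.

Given $(\sigma,\sigma')$, open each pair $\{a,b\}$ with $\tau_a\tau_b=1$ independently, with probability $1-e^{-4\beta J(a-b)}$. We call these the \emph{random edges}. In addition, join consecutive sites of each lock. The \emph{clusters} are the components of the resulting graph.

\begin{lemma}\label{l.swap}
Let $Q$ be a union of clusters, disjoint from $R$. Exchange $\sigma$ and $\sigma'$ on $Q$, keeping the edges. This preserves $\sigma+\sigma'$ and the joint weight of spins and edges, and the new pair is in $\Omega_j\times\Omega_{j'}$. The two heights are exchanged in the columns whose lock is in $Q$, and are unchanged in the others.
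\end{lemma}

\begin{proof}
Given $\sigma+\sigma'$, the product $\wt(\sigma)\wt(\sigma')$ is proportional to $\exp(2\beta\sum J(a-b)\tau_a\tau_b)$. As in the Edwards--Sokal coupling, the joint weight depends on the signs of $\tau$ only through the constraint that $\tau_a=\tau_b$ on open random edges. The exchange respects this constraint.

Consider now a column which agrees with $\sigma$ on the lock, and with $\sigma$ or $\sigma'$ at each other site. By maximality, every segment starting immediately above the lock has fewer than half of its sites in $\Delta$. So $n_x(h)$ is strictly larger when $h$ is above the lock than when $h$ is at its top. The same holds below. Along the lock, $n_x$ differs by a constant from its value for $\sigma$. The minimisers are thus those of $\sigma$. The same argument applies to $\sigma'$.
\end{proof}

The clusters are determined by $\sigma+\sigma'$ and the edges. Hence the swap is injective whenever $Q$ is chosen as a function of the clusters.

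\subsection{Connection probabilities.}
Write $a\sim b$ if $a$ and $b$ are joined by a path with no interior vertex in $S$.

\begin{lemma}\label{l.path}
Conditionally on regular $\sigma$ and $\sigma'$, for all sites $a,b$ within distance $L$ of the slabs,
\[
\P(a\sim b\mid\sigma,\sigma')\leq C\beta\,e^{\eta(\xi(a)+\xi'(a))}\,\tilde\kappa(a-b)\leq N^\delta\kappa(a-b).
\]
\end{lemma}

\begin{proof}
An interior vertex of the path lies in $\Delta$ or in the part of a lock outside $S$. By Lemma \ref{l.heavy}(a), it lies in a heavy set. Apply greedy selection to all heavy sets. Partition their union, with $a$ and $b$ removed, into cells indexed by the chosen sets $F$, in such a way that the cell of $F$ is within distance $2|F|$ of $z_F$.

Any two sites $z,z'$ are joined by an edge with probability at most $C\beta\kappa(z-z')$. For nearest neighbours this bound is trivial. So the cells of $F$ and $F'$ are joined with probability at most $C\beta|F|^5|F'|^5\kappa(z_F-z_{F'})$, independently for distinct pairs of cells. Erasing loops, we get
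\[
\P(a\sim b\mid\sigma,\sigma')\leq\sum_{k\geq0}\ \sum_{F_1,\dots,F_k}(C\beta)^{k+1}\prod_{i=1}^k|F_i|^{10}\prod_{i=1}^{k+1}\kappa(z_i-z_{i-1}),
\]
where the $F_i$ are distinct chosen sets, $z_i=z_{F_i}$, $z_0=a$ and $z_{k+1}=b$.

Each such sequence is a chain from $a$, so $\frac\theta K\sum|F_i|\leq8\,\cost+\xi(a)+\xi'(a)$. In other words,
\[
1\leq e^{\eta(\xi(a)+\xi'(a))}\prod_{i=1}^k\la z_i-z_{i-1}\ra^{8\eta}e^{-\eta(\theta/K-8)|F_i|}.
\]
Multiply each term by this bound. Since $\beta\sup_{n\geq1}n^{10}e^{-\eta(\theta/K-8)n}\to0$ as $\beta\to\infty$, we may sum over $z_1,\dots,z_k$, using $\tilde\kappa*\tilde\kappa\leq C\tilde\kappa$, and then over $k$. The second inequality follows from $\xi,\xi'\leq\log N$ and $\la a-b\ra\leq CN^2$.
\end{proof}

\begin{corollary}\label{c.compare}
For all sites $a,b$,
\begin{align}
|\E\sigma_a-\E\sigma'_a|&\leq2N^\delta\sum_{z\in S\cup R}\kappa(a-z)+4N^{-40},\label{e.mean}\\
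|\Cov(\sigma_a,\sigma_b)|&\leq2N^\delta\kappa(a-b)+4N^{-40}.\label{e.cov}
\end{align}
\end{corollary}

\begin{proof}
On the event that the cluster of $a$ avoids $S\cup R$, swapping this cluster preserves the measure and changes the sign of $\tau_a$. Outside this event, $a\sim z$ for some $z\in S\cup R$. This proves \eqref{e.mean}. For \eqref{e.cov}, take $(j',\phi')=(j,\phi)$, so that $\Cov(\sigma_a,\sigma_b)=2\E[\tau_a\tau_b]$, and swap the cluster of $a$ when it avoids $b$.
\end{proof}

\subsection{The magnetisation given the interface.}

\begin{lemma}\label{l.bulk}
There are numbers $m_N^\pm\to m^*$ such that, for all good $\phi$, all $x$, and all half-integers $0<\ell\leq N$,
\[
|m_\phi(x,\phi_x\pm\ell)\mp m_N^\pm|\leq N^{2\delta}\ell^{-s}.
\]
\end{lemma}

\begin{proof}
We treat the upper side, the other being identical. Fix a good $\phi^\circ$ and a site $a^\circ$ in one of the rows $L-2N<y<L-N$. Let $m_N^+=m_{\phi^\circ}(a^\circ)$. Given a good $\phi$ and a site $a$ above it, compare $\P_{0,\phi}$ with the translate of $\P_{0,\phi^\circ}$ by $a-a^\circ$. For $a=(x,\phi_x+\ell)$, the set $S\cup R$ is at distance at least $\ell-3\log N$ from $a$. The estimate follows from \eqref{e.mean} and \eqref{e.tail} when $\ell\geq6\log N$, and it is trivial otherwise. The same comparison shows that $m_\phi(a)=m_N^++o(1)$ throughout the rows $L-2N<y<L-N$.

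Let $\nu$ be a subsequential local limit of $\P$, seen from a uniform site of these rows. It is a translation-invariant Gibbs measure of the planar model. Its magnetisation is $\lim m_N^+$, by Lemma \ref{l.good}. By \cite[Theorem 1]{Rao}, every such measure is a mixture of the plus and minus states. Under the minus state, a given vertical segment of $k$ sites is at least half minus with probability at least $\frac12$. Under $\nu$ this probability is at most $2e^{-100k}$, by Lemma \ref{l.heavy} and \eqref{e.xi}. So $\nu$ is the plus state.
\end{proof}

Put $m_N=\frac12(m_N^++m_N^-)$. Since $\beta$ is large, $m_N\geq\frac12$.

\begin{corollary}\label{c.column}
If $\phi,\phi'$ are good and $n=\max|\phi-\phi'|\leq N$, then for every $x$,
\[
\sum_y\big|m_\phi(x,y)-m_{\phi'}(x,y)-m_N\big(\sgn(y-\phi_x)-\sgn(y-\phi'_x)\big)\big|\leq N^{3\delta}n^{1-s}.
\]
\end{corollary}

\begin{proof}
We may assume $n\geq1$. By Lemma \ref{l.bulk}, the sites of $S$ contribute at most $CN^{2\delta}n^{1-s}$. By \eqref{e.mean} and \eqref{e.tail}, a site outside $S$ at vertical distance $\ell\geq6\log N$ from the nearer height contributes at most $CN^\delta\min(\ell^{-s},n\ell^{-1-s})$. There are $O(\log N)$ other sites.
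\end{proof}

\section{Upper bound on the Fisher information}\label{s.fisher}

Fix an integer $n_0$. In this section $U$ and $U'$ are non-empty proper subsets of $\T$, each made of at most $n_0$ intervals. Constants may depend on $\beta$ and $n_0$, and all error terms are uniform in the sets and in $\phi$. Note that there are at most $Cr$ pairs $(x,x')\in U\times U^c$ with $|x-x'|=r$.

\subsection{Steps are not too expensive.}

\begin{proposition}\label{pr.diag}
With $\pi$-probability $1-o(1)$, we have $\pi(\phi+1_U)\geq N^{-\delta}\pi(\phi)$.
\end{proposition}

\begin{proof}
By Lemmas \ref{l.anchor} and \ref{l.good}, we may restrict to good $\phi$ with the following property: with $\P_{0,\phi}$-probability at least $\frac12$, the configuration is regular and $\xi(o_x)\leq2\log\log N$ at every endpoint $x$ of $U$.

Take $\sigma\sim\P_{1,\phi+1}$ and $\sigma'\sim\P_{0,\phi}$. Then $S=\{o_x:x\in\T\}$, and $R$ consists of two rows. Condition on spins which satisfy the above event (translated by one row in the case of $\sigma$). By Lemma \ref{l.path} and \eqref{e.tail}, $S$ is connected to $R$ with probability at most
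\begin{equation}\label{e.rows}
CN^{1+\delta}D^{-1-s}=o(N^{-s}).
\end{equation}

Let $x\in U$ and $x'\notin U$. Some endpoint of $U$ is within $|x-x'|$ of $x$. So \eqref{e.lip} and \eqref{e.slope} give $e^{\xi(o_x)+\xi'(o_x)}\leq C(\log N)^{12}|x-x'|^8$. By the first bound in Lemma \ref{l.path},
\[
\P(o_x\sim o_{x'}\mid\sigma,\sigma')\leq C(\log N)^{12\eta}|x-x'|^{16\eta-\alpha}.
\]
The sum of this over the pairs with $|x-x'|>\sqrt{\log N}$ is $o(1)$.

Consider next the columns within $\sqrt{\log N}$ of an endpoint of $U$. By Lemma \ref{l.heavy}, each of their locks has $O(\log\log N)$ sites. Therefore all the random edges at these locks are closed with probability at least $\exp(-C\sqrt{\log N}\log\log N)=N^{-o(1)}$. This excludes $o_x\sim o_{x'}$ for the remaining pairs. By the Harris inequality, with probability $N^{-o(1)}$ the clusters of $\{o_x:x\in U\}$ avoid both $R$ and the rest of $S$.

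Swapping these clusters gives the heights $\phi+1-1_U$ in $\Omega_1$ and $\phi+1_U$ in $\Omega_0$. Hence
\[
\pi(\phi-1_U)\,\pi(\phi+1_U)\geq N^{-o(1)}\pi(\phi)^2.
\]
Finally, $\pi(\phi-1_U)/\pi(\phi)$ has mean at most $1$, so it is at most $N^{\delta/2}$ with probability $1-o(1)$.
\end{proof}

\subsection{The interaction between distant steps.}
For $U'\subset U$, let
\[
\rho=\frac{\pi(\phi+1_U)\,\pi(\phi+1_{U'})}{\pi(\phi)\,\pi(\phi+1_U+1_{U'})}.
\]

\begin{proposition}\label{pr.off}
Suppose that $\phi+1_U$ and $\phi+1_{U'}$ are good, and that $r=\dist(U',U^c)\geq N^{(1-s)/2}$. Then
\[
\rho\leq1+4\beta(m^*)^2\sum_{x\in U',\,x'\notin U}J(x-x',0)+o(r^{-s}).
\]
\end{proposition}

\begin{proof}
Put $A=U'$, $B=U^c$ and $\psi=\phi+1_U$. Then $\psi+1_{A\cup B}=\phi+1_{U'}+1$. Take $\sigma\sim\P_{1,\psi+1_{A\cup B}}$ and $\sigma'\sim\P_{0,\psi}$. The set $S=S_A\cup S_B$ has one site in each column of $A\cup B$. Let
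\[
\tilde A=\{(x,y):\dist(x,A)\leq w,\ |y-\psi_x|<w\},
\]
and define $\tilde B$ in the same way. We single out the direct interaction
\[
V=2\beta\sum_{a\in\tilde A,\,b\in\tilde B}J(a-b)\tau_a\tau_b,\qquad\text{for which}\quad\sum_{a\in\tilde A,\,b\in\tilde B}J(a-b)\leq Cw^2r^{-s}.
\]
Our parameters satisfy $w^4=o(r^s)$, $N^\delta w^3=o(r)$ and $N^{2\delta}=o(w^s)$. In particular $V^2=o(r^{-s})$.

Let $\P^\circ$ be obtained by tilting the law of $(\sigma,\sigma')$ by $e^{-V}$ and opening no edge between $\tilde A$ and $\tilde B$. Lemmas \ref{l.swap} and \ref{l.path} hold for this weight, with the same proofs. Non-regular configurations have probability $O(N^{-40})$, which is absorbed in all the errors below.

\smallskip
\emph{Step 1: the swap rarely fails.} Let $\cO$ be the event that $S_A$ is not connected to $S_B\cup R$. Connections to $R$ are bounded by \eqref{e.rows}. If $a\in S_A$, $b\in S_B$ and $a\sim b$, then the path visits some $z\notin\tilde A\cup\tilde B$. Such a site is at distance at least $w/2$ from both $a$ and $b$, and the events $a\sim z$ and $z\sim b$ occur disjointly. By the van den Berg--Kesten inequality, applied conditionally on the spins,
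\[
\P^\circ(a\sim b)\leq CN^{2\delta}\sum_{z:\,|z-a|,|z-b|\geq w/2}\kappa(a-z)\kappa(z-b)\leq CN^{2\delta}w^{-s}\kappa(a-b).
\]
Summing over $a$ and $b$ gives $\P^\circ(\cO^c)=o(r^{-s})$.

\smallskip
\emph{Step 2: the cost of the swap.} On $\cO$, swap the union $Q$ of the clusters meeting $S_A$, and let $\tilde V$ be the new value of $V$. The new heights are $\phi+1$ in $\Omega_1$ and $\phi+1_U+1_{U'}$ in $\Omega_0$. Therefore
\begin{equation}\label{e.ratio}
\rho^{-1}\geq\E^\circ[e^{\tilde V}1_\cO]\big/\E^\circ[e^V].
\end{equation}
A pair $(a,b)\in\tilde A\times\tilde B$ contributes to $V+\tilde V$ only if $Q$ contains both sites or neither. Consider the event that $\cO$ holds, $b\notin Q$, and the cluster of $a$ avoids $S\cup R\cup\{b\}$. On this event $\tau_a\tau_b$ has mean zero, as one sees by swapping that cluster. In the remaining cases, $b\sim z$ for some $z\in S_A$, or $a\sim z$ for some $z\in S_B\cup R\cup\{b\}$. These cases have probability at most $CN^\delta r^{-1-s}$. Thus $\E^\circ[(V+\tilde V)1_\cO]=o(r^{-s})$.

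Expanding \eqref{e.ratio} to first order gives $\rho\leq1+2\E^\circ V+o(r^{-s})$. Moreover $\E^\circ V=\E V+o(r^{-s})$. By \eqref{e.cov}, applied to $\sigma$ and to $\sigma'$, we conclude that
\begin{equation}\label{e.first}
\rho\leq1+4\beta\sum_{a\in\tilde A,\,b\in\tilde B}J(a-b)\,\E\tau_a\,\E\tau_b+o(r^{-s}).
\end{equation}

\smallskip
\emph{Step 3: each column carries the charge $-m^*$.} Let $q_x=\sum_{|y-\psi_x|<w}\E\tau(x,y)$. Suppose that $x$ is at distance at least $w$ from $U\setminus U'$. Compare the law of $\sigma$ with $\P_{1,\psi+1}$ by means of \eqref{e.mean}. This gives $\E\sigma(x,y)=m_\psi(x,y-1)+O(N^\delta w^{-1-s})$. The sum defining $q_x$ then telescopes, and by Lemma \ref{l.bulk},
\[
q_x=\tfrac12\Big(m_\psi(x,\psi_x-w-\tfrac12)-m_\psi(x,\psi_x+w-\tfrac12)\Big)+o(1)=-m^*+o(1).
\]

Only $O(w)$ other columns meet $\tilde A\cup\tilde B$. They contribute $O(w^3r^{-1-s})$ to \eqref{e.first}. Since $|\nabla J(a)|\leq CJ(a)/|a|$, replacing $J(a-b)$ by $J(x-x',\psi_x-\psi_{x'})$, where $x,x'$ are the columns of $a,b$, causes an error of the same order. It remains to use $J(x,y)\leq J(x,0)$ and $\sum_{x\in A,\,x'\in B}J(x-x',0)\leq Cr^{-s}$.
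\end{proof}

\subsection{An approximate score function.}
Define the Metropolis rate $c_U$, its flow $f_U$, and the divergence $W_U$ of this flow, by
\[
f_U(\phi)=\pi(\phi)c_U(\phi)=\min\big(\pi(\phi),N^\delta\pi(\phi+1_U)\big),\qquad W_U(\phi)=\frac{f_U(\phi-1_U)-f_U(\phi)}{\pi(\phi)}.
\]
Then $|W_U|\leq N^\delta$ and $0\leq c_U\leq1$. Proposition \ref{pr.diag} gives $\E c_U=1-o(1)$. For every function $\Phi$,
\begin{equation}\label{e.ibp}
\E[W_U\Phi(\phi)]=\E\big[c_U(\phi)\big(\Phi(\phi+1_U)-\Phi(\phi)\big)\big].
\end{equation}

Let $u$ be a non-constant real trigonometric polynomial on $\R/\Z$, and let $u_N(x)=N^Hu(x/N)$. For $p$ between $\min u_N$ and $\max u_N$, put $U_p=\{u_N>p\}$. These sets have a bounded number of components. Integrating over this range of $p$, define
\[
\Sigma_N=\int W_{U_p}\,dp.
\]
We also set $\lambda_n=4\beta(m^*)^2c_\alpha|2\pi n|^{1+s}$.

\begin{proposition}\label{pr.fisher}
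We have $\limsup_N\E\Sigma_N^2\leq\sum_n\lambda_n|\hat u(n)|^2$.
\end{proposition}

\begin{proof}
Let $U'\subset U$. Write $\phi_{ik}=\phi+i1_U+k1_{U'}$ and $\pi_{ik}=\pi(\phi_{ik})$. Expanding and reindexing, $\E[W_UW_{U'}]$ is the sum over $\phi\in\Z^\T$ of
\begin{equation}\label{e.square}
\frac{f_U(\phi_{00})f_{U'}(\phi_{00})}{\pi_{00}}+\frac{f_U(\phi_{01})f_{U'}(\phi_{10})}{\pi_{11}}-\frac{f_U(\phi_{00})f_{U'}(\phi_{10})}{\pi_{10}}-\frac{f_U(\phi_{01})f_{U'}(\phi_{00})}{\pi_{01}},
\end{equation}
with the convention $0/0=0$. Each positive term is at most $N^\delta\min(\pi_{10},\pi_{01})$. By Lemma \ref{l.good}, the $\phi$ for which $\phi_{10}$ or $\phi_{01}$ is not good contribute at most $o(N^{-s})$.

For the other $\phi$, all four $\pi_{ik}$ are positive. Let $c=c_U(\phi_{00})$, $\tilde c=c_U(\phi_{01})$, $c'=c_{U'}(\phi_{00})$ and $\tilde c'=c_{U'}(\phi_{10})$. Both $c/\tilde c$ and $c'/\tilde c'$ lie between $1$ and $\rho$. So \eqref{e.square} equals
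\[
\pi_{00}\big[(\rho-1)\tilde c\tilde c'+(c-\tilde c)(c'-\tilde c')\big]\leq\pi_{00}\,\tilde c\tilde c'\rho(\rho-1).
\]
By Proposition \ref{pr.off}, when $r=\dist(U',U^c)\geq N^{(1-s)/2}$,
\[
\E[W_UW_{U'}]\leq4\beta(m^*)^2\sum_{x\in U',\,x'\notin U}J(x-x',0)+o(r^{-s}).
\]

We apply this to $U=U_{p\wedge p'}$ and $U'=U_{p\vee p'}$, for which $r\geq N^{1-H}|p-p'|/\|u'\|_\infty$. Since $s<1$, the integral $\iint r^{-s}\,dp\,dp'$ is bounded. The pairs $(p,p')$ with $r<N^{(1-s)/2}$ have measure $O(N^{-(1-s)/2})=o(N^{-2\delta})$, so they are negligible. Hence
\[
\E\Sigma_N^2\leq4\beta(m^*)^2\sum_{\{x,x'\}}J(x-x',0)\big(u_N(x)-u_N(x')\big)^2+o(1).
\]
The sum equals $\la u_N,\Lambda_0u_N\ra=\sum_nN^{1+s}\hat\Lambda_0(2\pi n/N)|\hat u(n)|^2$, which gives the result.
\end{proof}

\section{Tightness and upper bound on the variance}\label{s.var}

\subsection{A preliminary H\"older estimate.}
Fix a smooth even function $\chi:\R\to[0,1]$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let $\omega(r)=\max_x|\phi_{x+r}-\phi_x|$ and $\Theta=\max_{r\geq1}r^{-H}\omega(r)$.

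\begin{proposition}\label{pr.holder}
With probability tending to one, $\Theta\leq N^{4\delta/s}$.
\end{proposition}

\begin{proof}
We view $\phi$ and $m_\phi$ as periodic functions of $x\in\Z$. For dyadic $1\leq r\leq N$, let $\Pi_r$ be the Fourier multiplier $\chi(rk)-\chi(2rk)$. On its support $\frac12\leq|rk|\leq2$. We may therefore define
\[
u_r(x)=\int_{-\pi}^\pi\frac{\chi(rk)-\chi(2rk)}{(1-e^{ikr})\hat\Lambda_0(k)}\,e^{-ikx}\,\frac{dk}{2\pi},\qquad G_r(x,y)=\Lambda_yu_r(x).
\]
By construction,
\begin{equation}\label{e.LP}
\Pi_r\phi(x_0)=\sum_{x\in\Z}G_r(x-x_0,0)(\phi_x-\phi_{x+r}).
\end{equation}
Integration by parts gives $|\nabla^iu_r(x)|\leq Cr^{s-i}(1+|x|/r)^{-4}$ for $i=0,2$. Write $\Lambda_yu_r$ in terms of symmetric second differences. Splitting the sum at $|z|=(r+|x|)/2$ gives the first bound below, and \eqref{e.diff} gives the second:
\begin{equation}\label{e.G}
|G_r(x,y)|\leq\frac Cr\Big(1+\frac{|x|}r\Big)^{-\alpha},\qquad|G_r(x,y)-G_r(x,0)|\leq\frac Cr\Big(\frac{|y|}r\Big)^{1-s}.
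\end{equation}

By Parseval's identity, the periodisation $u$ of $u_r$ satisfies $\la u,\Lambda_0u\ra\leq Cr^s$. We use Proposition \ref{pr.GD} with $I=[-L,L]$, and a union bound. With probability tending to one, $\phi$ is good and
\begin{equation}\label{e.union}
\Big|\sum_{x\in\Z,\,|y|<L}G_r(x-x_0,y-y_0)m_\phi(x,y)\Big|\leq r^H\log N
\end{equation}
for all $x_0$, all rows $|y_0|\leq L+1$ and all dyadic $r\leq N$.

Take $y_0=\phi_{x_0}+\frac12$, subtract the sums in \eqref{e.union} for $x_0$ and $x_0+r$, and apply Corollary \ref{c.column} with $\phi'=\phi_{\cdot+r}$. If $r\geq(\log N)^2$, then by \eqref{e.slope} the sites $(x,y)$ between $\phi$ and $\phi'$ satisfy $|y-y_0|\leq2\eps(r+|x-x_0|)$. Using \eqref{e.LP} and \eqref{e.G}, we obtain
\begin{equation}\label{e.block}
\|\Pi_r\phi\|_\infty\leq C\big(r^H\log N+N^{3\delta}\omega(r)^{1-s}+\eps'\omega(r)\big),
\end{equation}
where
\[
\eps'=\sup_{r\geq1}\frac1r\sum_{x\in\Z}\min\Big\{\Big(1+\frac{|x|}r\Big)^{-\alpha},\ \eps^{1-s}\Big(1+\frac{|x|}r\Big)^{1-s}\Big\}
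\]
tends to $0$ as $\beta\to\infty$. For $r<(\log N)^2$, the bound \eqref{e.block} also holds, since $\|\Pi_r\phi\|_\infty\leq C\omega(r)$ and $\omega(r)\leq(\log N)^2$.

The function $\phi-\bar\phi-\sum_r\Pi_r\phi$ is bounded by $C\omega(1)\leq C\log N$. By Bernstein's inequality, for every $r\geq1$,
\[
\omega(r)\leq C\log N+C\sum_{r'\text{ dyadic}}\min(1,r/r')\|\Pi_{r'}\phi\|_\infty.
\]
With \eqref{e.block} this gives $\Theta\leq C(\log N+N^{3\delta}\Theta^{1-s}+\eps'\Theta)$. For large $\beta$ we have $C\eps'\leq\frac12$, and the claim follows.
\end{proof}

\subsection{The sharp bound.}

\begin{proposition}\label{pr.var}
The sequence $(h_N)$ is tight in $C(\R/\Z)$. Every subsequential limit $h$ satisfies
\[
\E\Big(\int_0^1fh\Big)^2\leq\sum_{n\neq0}|\hat f(n)|^2/\lambda_n
\]
for all real trigonometric polynomials $f$.
\end{proposition}

\begin{proof}
We first centre the test functions near the interface. Let $W=\lfloor N^{3/4}\rfloor$. Consider the probability measure on pairs $(\phi,j)$, with $j\in\Z$, which is proportional to $\pi(\phi)1_{\max_x|\phi_x-j|\leq W}$. By Proposition \ref{pr.holder}, $\max\phi-\min\phi\leq N^{H+4\delta/s}=o(W)$ with probability tending to one. So the marginal law of $\phi$ is within $o(1)$ of $\pi$ in total variation, and we may work under this measure. Given $j$, it is a conditioned measure of the kind considered in Proposition \ref{pr.GD}.

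For $0<|n|\leq w$, let $k=2\pi n/N$ and $y_0=j+\frac12$, and define
\[
Y_n=-\frac1{2m_NN^{1+H}}\sum_{x\in\T,\,|y|<L}e^{-ikx}\frac{\hat\Lambda_{y-y_0}(k)}{\hat\Lambda_0(k)}m_\phi(x,y).
\]
Set $Y(t)=\sum_{n\neq0}\chi(2\pi n/w)Y_ne^{2\pi int}$. Whenever $a_{-n}=\bar a_n$, Proposition \ref{pr.GD} gives
\begin{equation}\label{e.subG}
\E\exp\Big(\sum_na_nY_n\Big)\leq\exp\Big(\sum_n\frac{|a_n|^2}{2\lambda_{n,N}}\Big),\qquad\lambda_{n,N}=4\beta m_N^2N^{1+s}\hat\Lambda_0(2\pi n/N).
\end{equation}
Here $\lambda_{n,N}\geq c|n|^{1+s}$ and $\lambda_{n,N}\to\lambda_n$. Thus $Y(t)-Y(t')$ is sub-Gaussian with variance parameter at most $C|t-t'|^s$, and $Y$ is tight by Kolmogorov's criterion. By \eqref{e.subG} and Fatou's lemma, its limits satisfy the desired bound. It remains to show that $\|h_N-Y\|_\infty\to0$ in probability.

Assume that $\phi$ is good and that $\Theta\leq N^{4\delta/s}$. Apply Corollary \ref{c.column} with $\phi'=\phi_{\cdot+r}$, and average over $r\in\T$. The averages of $m_{\phi'}$ and $\phi'$ do not depend on $x$, so they are annihilated by $e^{-ikx}$. Together with \eqref{e.symbol}, this gives
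\[
\Big|Y_n-\frac1{N^{1+H}}\sum_xe^{-ikx}\phi_x\Big|\leq CN^{7\delta/s}\big(N^{-sH}+(wN^{-1/4})^{1-s}\big)=o(1/w).
\]
Moreover, applying the multiplier $\chi(kN/w)$ changes $N^{-H}\phi$ by at most $C\Theta w^{-H}=o(1)$. So $h_N-Y\to0$ uniformly on the points $x/N$. The tightness of $Y$ extends this to the whole circle.
\end{proof}

\section{Proof of the main Theorem (Theorem \ref{th.main})}\label{s.proof}

The assertion about contours follows from \eqref{e.reg} and Lemma \ref{l.heavy}(c).

Let $h$ be a subsequential limit of $h_N$. Fix a non-zero real trigonometric polynomial $f$ with zero mean, and put
\[
X=\int_0^1fh,\qquad\hat u(n)=\frac{\hat f(n)}{\lambda_n}\quad(n\neq0),\qquad v=\int_0^1fu=\sum_{n\neq0}\frac{|\hat f(n)|^2}{\lambda_n}=\sum_{n\neq0}\lambda_n|\hat u(n)|^2,
\]
with $\hat u(0)=0$. Along the subsequence, $X_N=N^{-1-H}\sum_xf(x/N)\phi_x$ converges in law to $X$. Adding $1_{U_p}$ to $\phi$ increases $X_N$ by a deterministic amount $d_p=O(N^{-H})$, and $\int d_p\,dp\to v$.

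Let $\Phi$ be a bounded function with two bounded derivatives. The range of $p$ has length $O(N^H)$, and $\E c_{U_p}\to1$ uniformly in $p$. So \eqref{e.ibp} gives
\[
\E[\Sigma_N\Phi(X_N)]=\int\E\big[c_{U_p}\big(\Phi(X_N+d_p)-\Phi(X_N)\big)\big]dp\longrightarrow v\,\E\Phi'(X).
\]
By Cauchy--Schwarz and Proposition \ref{pr.fisher},
\begin{equation}\label{e.CR}
v\,\big(\E\Phi'(X)\big)^2\leq\E\Phi(X)^2.
\end{equation}

Proposition \ref{pr.var} gives $\E X^2\leq v$. By truncation, \eqref{e.CR} therefore extends to $\Phi(x)=x+tg(x)$, for $g\in C_c^\infty(\R)$ and $t\in\R$:
\[
v\big(1+t\,\E g'(X)\big)^2\leq v+2t\,\E[Xg(X)]+t^2\,\E g(X)^2.
\]
Letting $t\to0$ from both sides, we get $\E[Xg(X)]=v\,\E g'(X)$. This is Stein's characterisation of the centred Gaussian law of variance $v$. That is also the law of $(2m^*\sqrt\beta)^{-1}\int fB^H$. Since $f$ was arbitrary and $\int h=0$, the law of $h$ is identified. Together with tightness, this proves the theorem. \qed

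\section{Concluding remarks and Open problems}

Theorem \ref{th.main} is restricted to low temperatures and to horizontally periodic boundary conditions. The temperature assumption makes the defects sparse. Periodicity is used above all in Proposition \ref{pr.GD}. The choice $L=N^2$ ensures that the frozen spins exert a negligible force on the interface.

\begin{OP}
Extend Theorem \ref{th.main} to all $\beta>\beta_c$. Propositions \ref{pr.GD} and \ref{pr.peierls} hold at every temperature. The main missing input is a substitute for Lemma \ref{l.path} when the defects are not sparse.
\end{OP}

\begin{OP}
Find the scaling limit in a box with Dobrushin boundary conditions. Frozen spins have magnetisation $\pm1$ rather than $\pm m^*$. Heuristically, the interaction of the interface with the exterior should then carry a factor $m^*$ instead of $(m^*)^2$. If so, the limit differs from the Dirichlet fractional Brownian motion of \cite{Gar}, in a way which depends on the temperature.
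\end{OP}

\begin{OP}
Show that for $\alpha=3$ the interface is Brownian on the scale $\sqrt{N/\log N}$, still with an explicit amplitude. The factors $N^\delta$ lost in our estimates are too large for this case.
\end{OP}

\begin{thebibliography}{CELR24}
\bibitem[ABEH]{ABEH} L. Affonso, R. Bissacot, E. O. Endo and S. Handa. Long-range Ising models: contours, phase transitions and decaying fields. \emph{J. Eur. Math. Soc.}, 2025.
\bibitem[AK96]{AK} R. Aharoni and U. Keich. A generalization of the Ahlswede--Daykin inequality. \emph{Discrete Math.} 152, 1996.
\bibitem[Bar49]{Bar} E. W. Barankin. Locally best unbiased estimates. \emph{Ann. Math. Statist.} 20, 1949.
\bibitem[Ber93]{vdB} J. van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. \emph{Comm. Math. Phys.} 152, 1993.
\bibitem[CDFL26]{CDFL} C. Chalhoub, P. Dario, C. Faipeur and A. Le Ny. Delocalisation and scaling limit for the disordered long-range Discrete Gaussian Chain. arXiv:2609.18786.
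\bibitem[CMR98]{CMR} L. Chayes, J. Machta and O. Redner. Graphical representations for Ising systems in external fields. \emph{J. Stat. Phys.} 93, 1998.
\bibitem[CDL24]{CDL} L. Coquille, P. Dario and A. Le Ny. Quantitative delocalisation for the Gaussian and $q$-SOS long-range chains. arXiv:2412.15782.
\bibitem[CELR18]{CELR} L. Coquille, A. van Enter, A. Le Ny and W. Ruszel. Absence of Dobrushin states for $2d$ long-range Ising models. \emph{J. Stat. Phys.} 172, 2018.
\bibitem[CELR24]{CELR2} L. Coquille, A. van Enter, A. Le Ny and W. Ruszel. Absence of shift-invariant Gibbs states (delocalisation) for one-dimensional $\Z$-valued fields with long-range interactions. arXiv:2401.17722.
\bibitem[Dob72]{Dob} R. L. Dobrushin. Gibbs state describing coexistence of phases for a three-dimensional Ising model. \emph{Theory Probab. Appl.} 17, 1972.
\bibitem[FILS78]{FILS} J. Fr\"ohlich, R. Israel, E. H. Lieb and B. Simon. Phase transitions and reflection positivity. I. \emph{Comm. Math. Phys.} 62, 1978.
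\bibitem[FS82]{FS} J. Fr\"ohlich and T. Spencer. The phase transition in the one-dimensional Ising model with $1/r^2$ interaction energy. \emph{Comm. Math. Phys.} 84, 1982.
\bibitem[FZ91]{FZ} J. Fr\"ohlich and B. Zegarlinski. The phase transition in the discrete Gaussian chain with $1/r^2$ interaction energy. \emph{J. Stat. Phys.} 63, 1991.
\bibitem[Gal72]{Gal} G. Gallavotti. The phase separation line in the two-dimensional Ising model. \emph{Comm. Math. Phys.} 27, 1972.
\bibitem[Gar23]{Gar} C. Garban. Invisibility of the integers for the discrete Gaussian chain via a Caffarelli--Silvestre extension of the discrete fractional Laplacian. arXiv:2312.04536.
\bibitem[GI05]{GI} L. Greenberg and D. Ioffe. On an invariance principle for phase separation lines. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 41, 2005.
\bibitem[Hig79]{Hig} Y. Higuchi. On some limit theorems related to the phase separation line in the two-dimensional Ising model. \emph{Z. Wahrsch. Verw. Gebiete} 50, 1979.
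\bibitem[JL26]{JL} J. Jiang and S. Lang. No roughening transition for the Ising model on $\Z^d$ with $d\geq4$. arXiv:2611.27805.
\bibitem[KH82]{KH} K. H. Kjaer and H. J. Hilhorst. The discrete Gaussian chain with $1/r^n$ interactions: exact results. \emph{J. Stat. Phys.} 28, 1982.
\bibitem[KL19]{KL} B. Klartag and J. Lehec. Poisson processes and a log-concave Bernstein theorem. \emph{Studia Math.} 247, 2019.
\bibitem[LL26]{LL} B. Laslier and E. Lubetzky. GFF for 3D Ising interfaces in three moves of Tetris. arXiv:2611.16943.
\bibitem[ND93]{ND} M. Napi\'orkowski and S. Dietrich. Structure of the effective Hamiltonian for liquid-vapor interfaces. \emph{Phys. Rev. E} 47, 1993.
\bibitem[Rao20]{Rao} A. Raoufi. Translation-invariant Gibbs states of the Ising model: general setting. \emph{Ann. Probab.} 48, 2020. arXiv:1710.07608.
\bibitem[RS93]{RS} Y. Rinott and M. Saks. Correlation inequalities and a conjecture for permanents. \emph{Combinatorica} 13, 1993.
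\bibitem[She05]{She} S. Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005.
\bibitem[SV07]{SV} S. Shlosman and Y. Vignaud. Dobrushin interfaces via reflection positivity. \emph{Comm. Math. Phys.} 276, 2007.
\end{thebibliography}

\end{document}
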